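\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sa}{\mathsf{a}}
\allowdisplaybreaks

\begin{document}

\title[Mazur--Tate elements]{A central limit theorem for Mazur--Tate elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Computations of Mazur and Rubin suggest that the coefficients of the Mazur--Tate elements of an elliptic curve become Gaussian as the degree of the field grows. We prove this in the cyclotomic $\Z_p$-extension, for every elliptic curve over $\Q$ and every odd prime $p$. More generally, the modular symbols at $t_1a/p^n,\dots,t_ra/p^n$ are asymptotically independent whenever the $t_j$ are algebraic $p$-adic units with irrational ratios. The main tool is an elimination argument in a nilpotent group, which we combine with theorems of Mozes--Shah and Schlickewei.
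\end{abstract}

\maketitle

\section{Introduction}

The plus modular symbols of an elliptic curve $E/\Q$, with newform $f$ and real period $\Omega_E$, are the rational numbers
\begin{equation}\label{symbol}
[x]:=\frac{\operatorname{Re}\Phi_f(x)}{\Omega_E}\quad (x\in\Q/\Z),\qquad\text{where}\quad \Phi_f(z):=2\pi i\int_{i\infty}^{z}f(w)\,dw .
\end{equation}
They satisfy $[-x]=[x]$. Their statistics were explored by Mazur and Rubin \cite{MR}, and Petridis and Risager \cite{PR} proved that $[a/q]$ is asymptotically normal when both $a$ and $q$ vary (see also \cite{BD,LS,No}). For a single prime denominator $q$, the variance was computed in \cite{BFKMMS}. It is asymptotic to $C_f\,\Omega_E^{-2}\log q$, where for a cusp form $f$ of weight $2$ on a group $\Gamma$ we put
\begin{equation}\label{Cf}
C_f:=\frac{16\pi^2}{\operatorname{vol}(\Gamma\backslash\mathbb H)}\int_{\Gamma\backslash\mathbb H}|f(x+iy)|^2\,dx\,dy .
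\end{equation}

In Iwasawa theory, modular symbols occur in sums. Let $p$ be an odd prime, $q=p^n$ and $\mu_{p-1}\subset\Z_p^\times$ the group of roots of unity. For $b\in\Z_p$, we read $b/q$ as an element of $\Q/\Z$ by reducing $b$ modulo $q$. The groups $G_n:=(\Z/q\Z)^\times/\mu_{p-1}$ are the Galois groups of the layers of the cyclotomic $\Z_p$-extension of $\Q$, and the \emph{Mazur--Tate elements} \cite{MT} of these layers are
\begin{equation}\label{theta}
\theta_n:=\sum_{a\in G_n}c_n(a)\,\sigma_a\in\Q[G_n],\qquad c_n(a):=\sum_{\eta\in\mu_{p-1}}\Bigl[\frac{\eta a}{q}\Bigr].
\end{equation}
Here $\sigma_a$ denotes $a$ as an element of the group ring. The $p$-adic $L$-function of $E$ is built from the $\theta_n$. If $\chi$ is a character of $G_n$ of conductor $q$, with Gauss sum $\tau(\chi)$, then
\begin{equation}\label{birch}
\chi(\theta_n)=\tau(\chi)L(E,\overline\chi,1)/\Omega_E .
\end{equation}

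Mazur and Rubin \cite{MR} raised the problem of how the coefficients of Mazur--Tate elements are distributed, and based on it a heuristic for the growth of Mordell--Weil groups in abelian fields. Their data point to a normal law when the degree of the field is large. For $p\geq5$, each coefficient in \eqref{theta} involves at least two essentially different symbols, so the question is whether the symbols $[\eta a/q]$ behave independently. The analogous question for the $p$-adic digits of the numbers $\eta a$ is at the heart of the Ferrero--Washington theorem \cite{FW}.

Earlier work on these sums concerns the first two moments. Rohrlich \cite{Ro} evaluated the mean of the $L$-values in \eqref{birch} over a Galois orbit, and Blomer, Burungale, Michel and Min \cite{BBMM} treated their second moment. Geng and Zhai \cite{GZ} recently used second moment and correlation estimates for differences of the $c_n(a)$ to prove Greenberg's $\mu=0$ conjecture for all large $p$. To our knowledge, for $p\geq5$ neither a limit law for $c_n(a)$ nor an asymptotic formula for any higher moment was known. The methods that average over denominators do not apply, since $q$ is fixed.

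Here we settle the problem for the cyclotomic $\Z_p$-extension.

\begin{theorem}\label{main}
Let $E$ be an elliptic curve over $\Q$, let $p$ be an odd prime and put
\[
V_n:=2(p-1)\,C_f\,\Omega_E^{-2}\log p^n .
\]
If $a$ is chosen uniformly from $G_n$, then as $n\to\infty$ the random variable $c_n(a)/\sqrt{V_n}$ converges to the standard normal law, in distribution and in all moments.
\end{theorem}

This follows from a more general independence statement.

\begin{theorem}\label{indep}
Let $p$ be any prime and $f_1,\dots,f_r\in S_2(\Gamma_1(N))$. Let $t_1,\dots,t_r\in\Z_p^\times$ be algebraic over $\Q$, with $t_i/t_j\notin\Q$ for $i\neq j$. Choose $a$ uniformly from $(\Z/p^n\Z)^\times$. As $n\to\infty$, the real and imaginary parts of
\[
\frac{\Phi_{f_j}(t_ja/p^n)}{\sqrt{\log p^n}}\qquad(1\le j\le r)
\]
converge jointly, in distribution and in all mixed moments, to $2r$ independent centred normal variables. The two that belong to $f_j$ have variance $C_{f_j}$.
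\end{theorem}

For example, $[a/5^n]$ and $[\sqrt{-1}\,a/5^n]$ are asymptotically independent after normalization. So are $[a/7^n]$, $[\omega a/7^n]$ and $[\omega^2a/7^n]$ for a primitive cube root of unity $\omega\in\Z_7$, although the three arguments add up to zero. Theorem \ref{main} shows that almost all coefficients of $\theta_n$ are nonzero and that asymptotically half are positive. By orthogonality, it also gives
\[
\sum_{\substack{\chi_1,\dots,\chi_{2k}\in\widehat{G}_n\\ \chi_1\cdots\chi_{2k}=1}}\chi_1(\theta_n)\cdots\chi_{2k}(\theta_n)\sim\frac{(2k)!}{2^kk!}\,|G_n|^{2k}\,V_n^{k}
\]
for every $k\geq1$.

In Section 2, we state the theorems of Mozes--Shah and Schlickewei and establish four preliminary results. The last of them, Theorem \ref{elim}, contains the main idea. A modular symbol at $b/q$ is essentially a slowly varying function of $b$ plus a slowly varying function of $b^{-1}$ modulo $q$. The translations that nearly preserve these functions do not commute. However, if their steps are divisible by a small fixed power of $q$, then they generate a nilpotent group of bounded class. This lets us remove all but one of the functions by the Cauchy--Schwarz inequality. Section 3 contains the proofs of Theorems \ref{main} and \ref{indep}, and Section 4 describes what the method leaves open.

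\section{Preliminaries}

From now on $p$ is any prime, $q=p^n$ and $L=\log q$. Limits are taken as $n\to\infty$, possibly along a subsequence, and dependence on $n$ is usually suppressed. We write $\|x\|$ for the distance from $x$ to $\Z$, and $\cO$ for the ring of elements of $\Z_p$ that are algebraic over $\Q$.

A \emph{cusp form} will mean a holomorphic cusp form of weight $2$ on a subgroup of finite index in $\mathrm{PSL}_2(\Z)$ that contains $z\mapsto z+1$. For such an $f$, the function $\phi_f:=\operatorname{Re}\Phi_f$ is harmonic, has period $1$ and satisfies
\begin{equation}\label{bloch}
|\nabla\phi_f(x+iy)|=2\pi|f(x+iy)|\ll 1/y .
\end{equation}

We use two deep results. The first is a special case of \cite[Theorem 1.1]{MS}, which rests on Ratner's measure classification.

\begin{theorem}[Mozes--Shah]\label{ms}
Let $\Lambda$ be a lattice in a connected Lie group $\mathcal G$ and $U$ a unipotent one-parameter subgroup. Let $\mu_n$ be the invariant probability measures on a sequence of periodic $U$-orbits in $\Lambda\backslash\mathcal G$, and suppose that they converge weakly to a probability measure $\mu$. Then $\operatorname{supp}\mu$ is a single orbit of the stabilizer of $\mu$ in $\mathcal G$. Moreover, there are $g_n\to1$ with $\operatorname{supp}\mu_n\subset(\operatorname{supp}\mu)g_n$ for all large $n$.
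\end{theorem}

The second is a special case of the $p$-adic Subspace Theorem \cite{Sch}.

\begin{theorem}[Schlickewei]\label{subspace}
Let $\ell_0,\dots,\ell_s$ be linearly independent linear forms in $s+1$ variables with coefficients in $\cO$, and let $\varepsilon>0$. The nonzero $\mathbf x\in\Z^{s+1}$ with
\[
\prod_{i=0}^s|x_i|\,|\ell_i(\mathbf x)|_p\le\bigl(\max_i|x_i|\bigr)^{-\varepsilon}
\]
lie in finitely many proper subspaces of $\Q^{s+1}$.
\end{theorem}

We first show that well separated translates of a cusp form are locally orthogonal. For a fixed irrational shift, the underlying equidistribution of pairs of horocycles goes back to Marklof and Str\"ombergsson \cite{MSt}. We need shifts that vary with $n$.

\begin{proposition}\label{horo}
Let $f$ be a cusp form and $\epsilon_1,\dots,\epsilon_J\in\{\pm1\}$. Let $y>0$, $b_1,\dots,b_J\in\R$ and $w\in C^1(\R/\Z)$ depend on $n$. Suppose that $y\to0$, that $|w|\le1$, that $\sup|w'|=o(1/y)$, and that $\|l(b_i-b_j)\|/y\to\infty$ for all $i\neq j$ and each integer $l\geq1$. Then
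\[
4\pi^2y^2\int_0^1\Bigl|\sum_{j=1}^J\epsilon_jf(x+b_j+iy)\Bigr|^2w(x)\,dx=\frac{JC_f}{4}\int_0^1w(x)\,dx+o(1).
\]
\end{proposition}

\begin{proof}
Let $G=\mathrm{PSL}_2(\R)$, let $\Gamma$ be the group of $f$ and put $X=\Gamma\backslash G$. Write $\su(x)$ and $\sa(y)$ for the elements $z\mapsto z+x$ and $z\mapsto yz$ of $G$. Let $b=b_i-b_j$ with $i\neq j$. We claim that the curves
\[
\xi(x)=\bigl(\Gamma\su(x)\sa(y),\,\Gamma\su(x+b)\sa(y)\bigr),\qquad x\in\R/\Z,
\]
become equidistributed in $X\times X$.

Since $\xi(x)(\su(t),\su(t))=\xi(x+ty)$, these curves are periodic orbits of $U=\{(\su(t),\su(t))\}$. Long closed horocycles equidistribute in $X$ \cite{Sa}. Hence any weak limit $\mu$ is a probability measure whose two marginals are Haar measure. By Theorem \ref{ms}, $\operatorname{supp}\mu$ is an orbit of the stabilizer $H\supset U$ of $\mu$. The Lie algebra of $H$ maps onto both factors, because otherwise a marginal would be carried by a null set. If $H\neq G\times G$, this Lie algebra is therefore the graph of an automorphism of $\mathfrak{sl}_2(\R)$ that fixes the generator of $\su(t)$. It follows that
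\[
H=\{(g,\su(-t_0)g\su(t_0)):g\in G\}
\]
for some $t_0\in\R$, as the group on the right is its own normalizer. Thus $\operatorname{supp}\mu=\{(\Gamma g,\Gamma\gamma g\su(t_0)):g\in G\}$ for some $\gamma\in G$. This orbit has finite volume, so $\gamma$ commensurates $\Gamma$. Consequently all elements of $\Gamma\gamma\Gamma$ are represented by integer matrices of one determinant $D>0$.

The last assertion of Theorem \ref{ms} now gives a bounded sequence $k_n\in G$ such that
\[
\su(x+b)\sa(y)\in\Gamma\gamma\Gamma\,\su(x)\sa(y)k_n\qquad\text{for all }x\in\R.
\]
With $\gamma_n=\su(b)\sa(y)k_n^{-1}\sa(y)^{-1}$, this says that $\su(x)\gamma_n\su(-x)$ lies in the countable set $\Gamma\gamma\Gamma$ for all $x$. By continuity it does not depend on $x$. Hence $\gamma_n=\su(c)$, where $Dc\in\Z$, and $k_n=\su((b-c)/y)$. So $\|Db\|\ll y$, contrary to hypothesis. This proves the claim.

Let $\Psi$ be a bounded continuous function on $X\times X$ with mean $\langle\Psi\rangle$, and let $\Psi_R$ be its average along $U$ over $0\le t\le R$. For fixed $R$, the bound on $w'$ and the claim give
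\begin{align*}
\Bigl|\int_0^1\bigl(\Psi(\xi(x))-\langle\Psi\rangle\bigr)w(x)\,dx\Bigr|&\le\int_0^1|\Psi_R(\xi(x))-\langle\Psi\rangle|\,dx+o(1)\\
&=\|\Psi_R-\langle\Psi\rangle\|_{L^1(X\times X)}+o(1).
\end{align*}
The horocycle flow is mixing, so $U$ is ergodic on $X\times X$ and the last norm tends to $0$ as $R\to\infty$. Hence the left-hand side is $o(1)$.

The function $\tilde f(g)=(f|_2g)(i)$ on $X$ is bounded, has mean zero and satisfies $\tilde f(\su(x)\sa(y))=yf(x+iy)$. Taking $\Psi(g,g')=\tilde f(g)\overline{\tilde f(g')}$ and translating $w$, we see that the cross terms in the proposition are $o(1)$. The same argument on $X$, applied to $|\tilde f|^2$, evaluates the diagonal terms, because $|\tilde f|^2$ has mean $C_f/(16\pi^2)$.
\end{proof}

For a cusp form $f$ and fixed $0<\alpha<\beta\le1$, put $\rho=e^{-C_f(\beta-\alpha)/4}$ and
\begin{equation}\label{F}
F(x):=\exp\Bigl(\frac{i\phi_f(x+iq^{\alpha-1})}{\sqrt L}\Bigr)-\rho\exp\Bigl(\frac{i\phi_f(x+iq^{\beta-1})}{\sqrt L}\Bigr).
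\end{equation}
For any function $W$, we write $W^{(1)}=W$ and $W^{(-1)}=\overline W$. The next result is a central limit theorem for the increment of $\phi_f$ between the two heights in \eqref{F}. Its proof uses Green's identity in the manner familiar from the study of Bloch functions \cite{Ma}.

\begin{proposition}\label{gauss}
Let $J\geq1$ and $\epsilon_1,\dots,\epsilon_J\in\{\pm1\}$, and let $b_1,\dots,b_J\in\R$ depend on $n$. Suppose that for all $i\neq j$, each integer $l\geq1$ and each $\lambda<\beta$, we have $\|l(b_i-b_j)\|\geq q^{\lambda-1}$ once $n$ is large. Then
\[
\int_0^1\prod_{j=1}^JF^{(\epsilon_j)}(x+b_j)\,dx\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Put $y_0=q^{\alpha-1}$, $y_1=q^{\beta-1}$ and $\vartheta=L^{-1/2}$. For $A\subset\{1,\dots,J\}$, define
\[
u(z)=\sum_{j\in A}\epsilon_j\phi_f(z+b_j),\qquad w(x)=\exp\Bigl(i\vartheta\sum_{j\notin A}\epsilon_j\phi_f(x+b_j+iy_1)\Bigr)
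\]
and
\[
K_A(y)=\int_0^1w(x)e^{i\vartheta u(x+iy)}\,dx .
\]
The integral in the proposition equals $\sum_A(-\rho)^{J-|A|}K_A(y_0)$, and $K_A(y_1)$ does not depend on $A$. Since $\sum_A(-1)^{|A|}=0$, it is enough to prove that
\begin{equation}\label{decay}
K_A(y_0)=\rho^{|A|}K_A(y_1)+o(1).
\end{equation}

As $u$ is harmonic, we have $(\partial_x^2+\partial_y^2)e^{i\vartheta u}=-\vartheta^2|\nabla u|^2e^{i\vartheta u}$. We integrate the $\partial_x^2$ term by parts once. Using $|w'|\ll\vartheta/y_1$ and $|\nabla u|\ll1/y$, we find that
\begin{equation}\label{ode}
yK_A''(y)=-\frac{\vartheta^2}{y}M(y)+O\Bigl(\frac{\vartheta^2}{y_1}\Bigr),\qquad M(y):=\int_0^1y^2|\nabla u|^2\,we^{i\vartheta u}\,dx .
\end{equation}
The left-hand side is the derivative of $yK_A'-K_A$, and $yK_A'(y)=O(\vartheta)$. Integrating \eqref{ode} from $q^{\lambda-1}$ to $y_1$ and using $\vartheta^2L=1$, we obtain
\[
K_A(q^{\lambda-1})=K_A(y_1)-\int_\lambda^\beta M(q^{t-1})\,dt+O(\vartheta)
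\]
uniformly for $\alpha\le\lambda\le\beta$.

For each fixed $t\in[\alpha,\beta)$, Proposition \ref{horo} applies at the height $y=q^{t-1}$ to the weight $we^{i\vartheta u}$, whose $x$-derivative is $O(\vartheta/y)$. It gives
\[
M(q^{t-1})=cK_A(q^{t-1})+o(1),\qquad c=|A|\,C_f/4 .
\]
Both $M$ and $K_A$ are bounded. By dominated convergence,
\[
K_A(q^{\lambda-1})=K_A(y_1)-c\int_\lambda^\beta K_A(q^{t-1})\,dt+o(1)
\]
uniformly in $\lambda$. Gronwall's inequality yields $K_A(q^{\lambda-1})=e^{-c(\beta-\lambda)}K_A(y_1)+o(1)$, and the case $\lambda=\alpha$ is \eqref{decay}.
\end{proof}

We next introduce the nilpotent group. Fix $\kappa\in(0,1)$ with $1/\kappa\notin\Z$, and put
\[
s=\lfloor1/\kappa\rfloor,\qquad k=\lfloor\kappa n\rfloor,\qquad d=p^k .
\]
Then $n-sk\to\infty$, and $q\mid d^{s+1}$ for large $n$. Let $\delta$ be an indeterminate and define
\[
\cN_i:=\bigl\{g\in\mathrm{SL}_2\bigl(\cO[\delta]/(\delta^{s+1})\bigr):g\equiv1\pmod{\delta^i}\bigr\},\qquad\cN:=\cN_1 .
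\]
The $\cN_i$ are normal in $\cN$, with $[\cN,\cN_i]\subset\cN_{i+1}$ and $\cN_{s+1}=\{1\}$. We single out
\[
T:=\begin{pmatrix}1&\delta\\0&1\end{pmatrix}\qquad\text{and the subgroup}\qquad\cT:=\Bigl\{\begin{pmatrix}1&r\delta\\0&1\end{pmatrix}:r\in\Q\cap\Z_p\Bigr\}.
\]

Fix $\nu\geq1$ and a unit residue class modulo $p^\nu$. Let $B_n\subset\Z/q\Z$ consist of the elements in this class, and let $\E$ denote the average over $B_n$. For large $n$, the substitution $\delta\mapsto d$ gives a homomorphism $\cN\to\mathrm{SL}_2(\Z/q\Z)$. Through it, the fixed group $\cN$ permutes $B_n$ by fractional linear transformations, and $\gamma b\equiv b\pmod d$ for all $\gamma\in\cN$.

The elements that commute with $T$ act by translations on each class modulo $d$. We need to know that these translations are separated in the sense of Proposition \ref{gauss}. The Subspace Theorem is applied below to a sum of powers, as in the work of Corvaja and Zannier \cite{CZ}.

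\begin{proposition}\label{sep}
If $\gamma\in\cN$ commutes with $T$, then $\gamma b-b\in\Z/q\Z$ depends only on $b$ modulo $d$. If in addition $\gamma\notin\cT$, then for each integer $l\geq1$ and each $\lambda<\min(1,2\kappa)$, the proportion of $b\in B_n$ with
\begin{equation}\label{bad}
\Bigl\|\frac{l(\gamma b-b)}{q}\Bigr\|<q^{\lambda-1}
\end{equation}
tends to $0$.
\end{proposition}

\begin{proof}
The relation $\gamma T=T\gamma$ says that $\delta\gamma_{21}=\delta(\gamma_{11}-\gamma_{22})=0$. Hence $\gamma_{12}\gamma_{21}=0$ and $\gamma_{11}\gamma_{22}=1$, so $\gamma_{11}^2\equiv1\pmod{\delta^s}$. As $\gamma_{11}+1\equiv2\pmod\delta$ is not a zero divisor modulo $\delta^s$, we get $\gamma_{11}\equiv1\pmod{\delta^s}$. Thus
\[
\gamma=\begin{pmatrix}1+v\delta^s&P(\delta)\\v'\delta^s&1-v\delta^s\end{pmatrix},\qquad P(\delta)=\sum_{i=1}^sP_i\delta^i,
\]
with $v,v',P_i\in\cO$. It follows that
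\[
\gamma b-b\equiv P(d)+d^sQ(b)\pmod q,\qquad Q(b):=2vb-v'b^2 .
\]
Since $q\mid d^{s+1}$, this proves the first assertion.

Suppose that $Q\neq0$. Put $m=n-sk$ and fix $h\geq1$. For large $n$, replacing $b$ by $b+p^{m-h}t$ preserves $B_n$ and changes $l(\gamma b-b)/q$ by $t\,lQ'(b)/p^{h}$ modulo $1$. If $lQ'(b)$ has $p$-adic valuation at most $h/2$, then as $t$ runs modulo $p^h$ we obtain at least $p^{h/2}$ values. They occur equally often and are spaced at least $p^{-h}$ apart, so for large $n$ at most one of them satisfies \eqref{bad}. The upper limit of the proportion in question is therefore at most $p^{-h/2}$ plus the relative measure of the set of $b$ for which $lQ'(b)$ has valuation greater than $h/2$. As $Q'$ is a nonzero polynomial, this tends to $0$ as $h\to\infty$.

Suppose instead that $Q=0$, so that \eqref{bad} does not involve $b$. Assume that \eqref{bad} holds for infinitely many $n$. For these $n$, there is an integer $x_0\equiv lP(d)\pmod q$ with $|x_0|<q^\lambda$. We apply Theorem \ref{subspace} to $\mathbf x=(x_0,d,\dots,d^s)$ and the forms
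\[
\ell_0=X_0-l\sum_{i=1}^sP_iX_i,\qquad\ell_i=X_i\quad(1\le i\le s).
\]
The product in that theorem is at most $q^{\lambda-1}$, while $\max_i|x_i|\le q$. So infinitely many of these points satisfy one nontrivial rational linear relation. Since $d\to\infty$, the relation involves $x_0$. Hence $x_0=\sum_{i=1}^sr_id^i$ for infinitely many $n$, with fixed $r_i\in\Q$, and then
\[
\sum_{i=1}^s(lP_i-r_i)d^i\in q\Z_p .
\]
If some $lP_i-r_i$ were nonzero, this sum would have valuation at most $sk+O(1)<n$. Thus $lP_i=r_i$ for all $i$. Finally, $|x_0|<q^\lambda=o(d^2)$ forces $r_i=0$ for $i\geq2$. We conclude that $\gamma\in\cT$, a contradiction.
\end{proof}

The following theorem reduces a correlation between functions with different, non-commuting invariances to correlations of a single function with its translates. The induction in its proof is modelled on the PET induction of Bergelson \cite{Be} and its nilpotent form due to Leibman \cite{Le}.

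\begin{theorem}\label{elim}
Let $g_0=T$, and let $g_1,\dots,g_m\in\cN\setminus\cT\cN_2$ satisfy $(g_j-1)^2=0$. Let $F_0,\dots,F_m$ be uniformly bounded functions on $B_n$ with $\sup|F_j\circ g_j-F_j|\to0$ for each $j$. Suppose that
\begin{equation}\label{hyp}
\E\prod_{i=1}^JF_0^{(\epsilon_i)}\circ\gamma_i\longrightarrow0
\end{equation}
for every $J\geq1$, all signs $\epsilon_i$ and all $\gamma_1,\dots,\gamma_J\in\cN$ that commute with $T$ and satisfy $\gamma_i\gamma_{i'}^{-1}\notin\cT$ for $i\neq i'$. Then $\E(F_0F_1\cdots F_m)\to0$.
\end{theorem}

\begin{proof}
Suppose not. Then there is a nonprincipal ultrafilter on the indices $n$ such that $\mathcal L(F_0\cdots F_m)\neq0$, where $\mathcal L(W)$ is the limit of $\E W$ along the ultrafilter. The functional $\mathcal L$ is positive and $\cN$-invariant.

A \emph{factor} is a triple $(j,\epsilon,\gamma)$ with $\gamma\in\cN$, standing for the function $F_j^{(\epsilon)}\circ\gamma$. We call $j$ its \emph{type}, $\gamma$ its \emph{position} and $\gamma^{-1}g_j\gamma$ its \emph{direction}. A factor is invariant under its direction up to a uniform error $o(1)$. Since $\cN/\cN_2$ is abelian, the direction is congruent to $g_j$ modulo $\cN_2$. We call a finite list of factors \emph{admissible} if
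\begin{enumerate}
\item[(a)] it contains $(0,1,1)$, that is, $F_0$ itself;
\item[(b)] the positions $\gamma,\gamma'$ of any two different entries of type $0$ satisfy $\gamma\gamma'^{-1}\notin\cT$;
\item[(c)] $\mathcal L$ does not vanish on the product of the entries.
\end{enumerate}
The list $F_0,\dots,F_m$ is admissible. If every entry of an admissible list has direction $T$, then every entry has type $0$ and a position that commutes with $T$, and (c) contradicts \eqref{hyp}. We will construct such a list.

\smallskip
\emph{Removing one direction.} Take an admissible list in which a direction $g\neq T$ occurs. Let $V$ be the product of the entries with direction $g$, and $W$ the product of the others. The latter include $F_0$. For every $H\geq1$, the invariance of $V$ and the Cauchy--Schwarz inequality give
\[
0<|\mathcal L(VW)|^2=\Bigl|\mathcal L\Bigl(V\cdot\frac1H\sum_{h=1}^HW\circ g^h\Bigr)\Bigr|^2\ll\frac1H\sum_{|h|<H}\bigl|\mathcal L\bigl(W\cdot\overline W\circ g^h\bigr)\bigr| .
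\]
Hence $\mathcal L(W\cdot\overline W\circ g^h)\neq0$ for infinitely many $h$. For each such $h$, the factors of $W\cdot\overline W\circ g^h$ form a list satisfying (a) and (c).

Condition (b) can fail only if $\gamma g^h\gamma'^{-1}\in\cT$, where $\gamma$ and $\gamma'$ are positions, possibly equal, of entries of type $0$ in $W$. For a given pair, this happens for at most one $h$. Indeed, suppose that it happens for $h\neq h'$, and put $g'=\gamma'g\gamma'^{-1}$. Then $g'^{\,h-h'}\in\cT$. As $(g'-1)^2=0$, we have $g'^{\,h-h'}=1+(h-h')(g'-1)$, and so $g'\in\cT$. But $g'$ is congruent to some $g_j$ modulo $\cN_2$, which forces $j=0$ and $g'=T$. Thus the entry at $\gamma'$ has direction $g$, contrary to the definition of $W$.

We may therefore choose $h$ so that the new list is admissible. We call this a \emph{move at $g$}. It replaces the set $\cD$ of directions by
\begin{equation}\label{move}
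(\cD\setminus\{g\})\cup g^{-h}(\cD\setminus\{g\})g^h .
\end{equation}

\smallskip
\emph{Termination.} Let $C$ be a coset of $\cN_i$, where $1\le i\le s$, and let $g\in C$. Conjugation by $g$ preserves $C$, and hence also its complement. Since $[\cN,\cN_i]\subset\cN_{i+1}$, it preserves each coset of $\cN_{i+1}$ inside $C$. So \eqref{move} has the following property.
\begin{enumerate}
\item[$(*)$] If a coset of $\cN_{i+1}$ inside $C$ is disjoint from $\cD$, it remains so after a move at an element of $C$.
\end{enumerate}

We show by downward induction on $i$ that any coset $C$ of $\cN_i$ with $T\notin C$ can be made disjoint from $\cD$ by finitely many moves at elements of $C$. If $i=s+1$, then $C$ is a single element and one move suffices. If $i\le s$, then $\cD$ meets finitely many cosets of $\cN_{i+1}$ inside $C$. We clear them one after another using the induction hypothesis. By $(*)$, no empty coset inside $C$ is refilled in the process.

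Now suppose that $\cD\subset T\cN_i$, which holds initially with $i=1$. Moves preserve this inclusion. We clear the finitely many occupied cosets of $\cN_{i+1}$ other than $T\cN_{i+1}$. By $(*)$ with $C=T\cN_i$, we then have $\cD\subset T\cN_{i+1}$. After $s$ such rounds, we reach an admissible list with $\cD=\{T\}$, which is the desired contradiction.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{indep}}

We first assemble the results of Section 2.

\begin{proposition}\label{halves}
Let $h_0,\dots,h_m$ be cusp forms and put $x_j(a)=u_ja^{e_j}$, where $u_j\in\cO^\times$ and $e_j\in\{\pm1\}$. Suppose that $u_i/u_j\notin\Q$ whenever $i\neq j$ and $e_i=e_j$. Define
\[
Z(\lambda_0,\dots,\lambda_m):=\E\exp\Bigl(\frac{i}{\sqrt L}\sum_{j=0}^m\phi_{h_j}\Bigl(\frac{x_j(a)}{q}+iq^{\lambda_j-1}\Bigr)\Bigr),
\]
where the average is over $a\in B_n$. Then $Z(0,\dots,0)\to\exp\bigl(-\frac14\sum_jC_{h_j}\bigr)$.
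\end{proposition}

\begin{proof}
Let $0<\alpha<\beta\le1$ with $\beta<2\alpha$, and let $\lambda_1,\dots,\lambda_m\in[\alpha,1]$. We first prove that
\begin{equation}\label{step}
Z(\alpha,\lambda_1,\dots,\lambda_m)=e^{-C_{h_0}(\beta-\alpha)/4}Z(\beta,\lambda_1,\dots,\lambda_m)+o(1).
\end{equation}
Choose $\kappa\in(\beta/2,\alpha)$ with $1/\kappa\notin\Z$. We take $b=x_0(a)$ as the new variable. It is again uniform on a unit residue class modulo $p^\nu$, which we now call $B_n$. For $j\geq1$, either $x_j=cb$ with $c\in\cO^\times\setminus\Q$, or $x_j=c/b$ with $c\in\cO^\times$. In these two cases we put, respectively,
\[
g_j=\begin{pmatrix}1&\delta/c\\0&1\end{pmatrix}\qquad\text{and}\qquad g_j=\begin{pmatrix}1&0\\\delta/c&1\end{pmatrix}.
\]
Then $g_j\notin\cT\cN_2$, and replacing $b$ by $g_jb$ replaces $x_j$ by $x_j+d$. The latter also holds for $g_0=T$.

Let $F_0(b)=F(b/q)$, where $F$ is given by \eqref{F} with $f=h_0$. For $j\geq1$, let
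\[
F_j(b)=\exp\bigl(iL^{-1/2}\phi_{h_j}(x_j/q+iq^{\lambda_j-1})\bigr).
\]
Then \eqref{step} states that $\E(F_0\cdots F_m)\to0$. By \eqref{bloch}, we have $|F_j\circ g_j-F_j|\ll q^{\kappa-\alpha}$ for all $j$. In view of Theorem \ref{elim}, it remains to verify \eqref{hyp}.

Let $\gamma_1,\dots,\gamma_J$ be as in \eqref{hyp}. By Proposition \ref{sep}, the numbers $b_i=(\gamma_ib-b)/q$ depend only on $b$ modulo $d$. As $b$ runs through a class modulo $d$, the points $b/q$ are evenly spaced in $\R/\Z$ at distance $d/q$. Since $|F'|\ll q^{1-\alpha}$, the average of the product in \eqref{hyp} over this class is
\[
I(b)+O(q^{\kappa-\alpha}),\qquad I(b):=\int_0^1\prod_{i=1}^JF^{(\epsilon_i)}(x+b_i)\,dx .
\]
If \eqref{hyp} failed, there would be $\varepsilon>0$ and infinitely many $n$ for which $|I(b)|\geq\varepsilon$ on a proportion at least $\varepsilon$ of $B_n$. For $i\neq i'$, we apply Proposition \ref{sep} to $\gamma_i\gamma_{i'}^{-1}$ at the point $\gamma_{i'}b$, noting that $\beta\le\min(1,2\kappa)$. It shows that for each fixed $K\geq1$, all but a proportion $o(1)$ of the $b$ satisfy
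\[
\|l(b_i-b_{i'})\|\geq q^{\beta-1/K-1}\qquad(i\neq i',\ 1\le l\le K).
\]
For each $K$, we can thus choose $n>K$ and $b\in B_n$ which satisfy these inequalities and have $|I(b)|\geq\varepsilon$. The resulting sequence contradicts Proposition \ref{gauss}. Hence \eqref{step} holds.

By symmetry, \eqref{step} holds in each coordinate. Given $\alpha\in(0,1)$, choose $\alpha=\alpha_0<\alpha_1<\dots<\alpha_R=1$ with $\alpha_{t+1}<2\alpha_t$. For $t=0,1,\dots,R-1$, raise the coordinates one at a time from $\alpha_t$ to $\alpha_{t+1}$. Since $Z(1,\dots,1)\to1$, we obtain
\begin{equation}\label{almost}
Z(\alpha,\dots,\alpha)\longrightarrow\exp\Bigl(-\frac{1-\alpha}{4}\sum_jC_{h_j}\Bigr).
\end{equation}

It remains to let $\alpha\to0$. Let $h=\sum_{l\geq1}a_le^{2\pi ilz}$ be one of the $h_j$, and put
\[
\Delta(x)=\phi_h(x+i/q)-\phi_h(x+iq^{\alpha-1}).
\]
By \eqref{bloch} and Parseval's identity, $\sum_{l\le Y}|a_l|^2\ll Y^2$. Summing over dyadic ranges gives
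\[
\int_0^1\Delta(x)^2\,dx=\frac12\sum_{l\geq1}\frac{|a_l|^2}{l^2}\bigl(e^{-2\pi l/q}-e^{-2\pi lq^{\alpha-1}}\bigr)^2\ll1+\alpha L .
\]
The function $\Delta$ varies by $O(1)$ on intervals of length $1/q$, and the $q/p^\nu$ points $x_j(a)/q$ are distinct. Therefore $\E\,\Delta(x_j(a)/q)^2\ll1+\alpha L$, with a constant independent of $\alpha$. It follows that
\[
|Z(0,\dots,0)-Z(\alpha,\dots,\alpha)|\ll\sqrt\alpha+L^{-1/2}.
\]
Together with \eqref{almost}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
After replacing $N$ by a multiple, we may write $N=p^\nu M$ with $\nu\geq1$ and $p\nmid M$. It suffices to prove the theorem with $a$ restricted to a fixed unit class modulo $p^\nu$, and along a sequence of $n$ for which $q$ is fixed modulo $N$.

Let $f\in S_2(\Gamma_1(N))$ and let $b$ be an integer prime to $p$. Choose an integer $b'$ with $Mbb'\equiv-1\pmod q$, and put
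\[
\gamma=\begin{pmatrix}b&-(Mbb'+1)/q\\q&-Mb'\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad f^*(z)=-M\,(f|_2\gamma)(Mz).
\]
The form $f|_2\gamma$ depends only on the bottom row of $\gamma$ modulo $N$. Hence $f^*$ depends only on $q$ modulo $N$ and on $b$ modulo $p^\nu$. Since $N\mid Mq$, the form $f|_2\gamma$ has period $M$, so $f^*$ is a cusp form in the sense of Section 2. Also $C_{f^*}=C_f$, because \eqref{Cf} is invariant under the weight $2$ action of $\mathrm{GL}_2^+(\Q)$.

We have $\gamma\infty=b/q$ and $\gamma((Mb'+i)/q)=(b+i)/q$. Splitting the path in \eqref{symbol} at $(b+i)/q$ gives
\[
\Phi_f\Bigl(\frac bq\Bigr)=\Phi_f\Bigl(\frac{b+i}{q}\Bigr)+\Phi_{f^*}\Bigl(\frac{b'}{q}+\frac{i}{Mq}\Bigr).
\]
By \eqref{bloch}, it follows that
\begin{equation}\label{split}
\operatorname{Re}\Phi_f\Bigl(\frac bq\Bigr)=\phi_f\Bigl(\frac{b+i}{q}\Bigr)+\phi_{f^*}\Bigl(\frac{b'+i}{q}\Bigr)+O(1).
\end{equation}
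We use \eqref{split} with $f=f_j$ and $b\equiv t_ja$, and apply Proposition \ref{halves} to the $2r$ pairs
\[
(f_j,\ t_ja)\qquad\text{and}\qquad\bigl(f_j^*,\ -(Mt_j)^{-1}a^{-1}\bigr)\qquad(1\le j\le r).
\]
The hypothesis on ratios holds because $t_i/t_j\notin\Q$. We may also replace each $f_j$ by $\zeta_jf_j$, with arbitrary $\zeta_j\in\mathbb C$. The conclusion is that
\[
\E\exp\Bigl(\frac{i}{\sqrt L}\sum_{j=1}^r\operatorname{Re}\bigl(\zeta_j\Phi_{f_j}(t_ja/q)\bigr)\Bigr)\longrightarrow\exp\Bigl(-\frac12\sum_{j=1}^r|\zeta_j|^2C_{f_j}\Bigr).
\]
L\'evy's continuity theorem now gives the convergence in distribution.

For the moments, it is enough to bound all even moments uniformly in $n$. This is Makarov's estimate \cite{Ma}, whose short proof we include. For a cusp form $h$ and $l\geq0$, put $I_l(y)=\int_0^1\phi_h(x+iy)^{2l}\,dx$. For $l\geq1$, harmonicity and \eqref{bloch} give
\[
I_l''(y)=2l(2l-1)\int_0^1\phi_h^{2l-2}|\nabla\phi_h|^2\,dx\ll I_{l-1}(y)/y^2 .
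\]
By Taylor's formula at $y=1$, we get $I_l(y)\ll1+\int_y^1I_{l-1}(v)\,dv/v$ for $y\le1$. Induction yields $I_l(y)\ll(1+\log(1/y))^l$. As before, $\phi_h(x+i/q)$ varies by $O(1)$ on intervals of length $1/q$. So \eqref{split} shows that $\E\,(\operatorname{Re}\Phi_f(b/q))^{2l}\ll L^l$. The same holds for the imaginary part, on replacing $f$ by $-if$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=(p-1)/2$, and let $t_1,\dots,t_r$ represent $\mu_{p-1}/\{\pm1\}$. For $i\neq j$, the ratio $t_i/t_j$ is a root of unity other than $\pm1$, so it is irrational. Since $[-x]=[x]$, we have
\[
c_n(a)=\frac{2}{\Omega_E}\sum_{j=1}^r\operatorname{Re}\Phi_f(t_ja/q).
\]
By Theorem \ref{indep}, the variable $c_n(a)/\sqrt L$ converges, in distribution and in all moments, to a centred normal variable of variance $4rC_f\Omega_E^{-2}=V_n/L$.
\end{proof}

\section{Further comments}

We close with one extension and three questions that the method leaves open.

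First, Theorem \ref{indep} is not confined to the trivial branch. It gives the joint limit law of the sums of plus or minus symbols weighted by the characters of $\mu_{p-1}$. It also allows a fixed tame conductor $m$, since $f(z+b/m)$ is a cusp form on $\Gamma_1(Nm^2)$.

Second, one would like to know that the symbols $[\eta a/p^n]$ are independent modulo a fixed prime. That is the kind of statement needed to carry the argument of \cite{FW} over to Greenberg's conjecture at every $p$, and we do not prove it. In the proof of Proposition \ref{halves}, we discard a part of each path of hyperbolic length $\alpha\log q$. This is harmless at the scale $\sqrt{\log q}$, but not modulo a prime.

Third, our results are for powers of a fixed prime. The group $\cN$ has no counterpart when $q$ is prime, and the distribution questions of \cite{MR} for general conductors, or for cyclic fields of a fixed degree, are not addressed here.

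Finally, Theorems \ref{ms}, \ref{subspace} and \ref{elim} are used qualitatively, so the proof gives no rate of convergence. A rate, especially one that is uniform in $p$, would be of interest.

\end{document}
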